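\documentclass[11pt]{amsart}
\usepackage{amsmath, amsthm, amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\def\PP{{\mathbf P}}
\def\OO{\mathcal{O}}
\def\cM{\mathcal{M}}
\def\cN{\mathcal{N}}
\def\cF{\mathcal{F}}
\def\cG{\mathcal{G}}
\def\VV{\mathsf{V}}
\def\ev{\mathrm{ev}}
\def\ind{\mathrm{ind}}
\def\Sym{\mathrm{Sym}}

\title{The linear syzygies of general curves of degree at most $2g$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a general curve of genus $g$, embedded in $\PP^r$ by a general line bundle of degree $d=g+r\leq 2g$, satisfies property $N_p$ up to $p=(1-o(1))\,r^2/d$, as $r^2/d\to\infty$. This is asymptotically sharp for every ratio $d/g$. The proof uses secant lines and elliptic tails, in a degeneration which is chosen anew at each step of an induction.
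\end{abstract}

\maketitle
\setcounter{section}{-1}
\section{Introduction}

For how many steps is the resolution of a projective curve linear? In large degree the question is classical. Extending work of Castelnuovo and Mumford, Green \cite{G} showed that a line bundle of degree at least $2g+1+p$ on a curve of genus $g$ has \emph{property $N_p$}: the embedded curve is projectively normal, and its resolution starts with quadrics and is linear for $p$ steps. In degree below $2g$ the answer depends on the curve, and much less is known, even when the curve and the line bundle are both general. In this paper we give the asymptotic answer for a general pair, in all these degrees at once.

\vskip 3pt

We work over $\mathbb C$. Pairs $[C,L]$, with $C$ a smooth curve of genus $g$ and $L$ a line bundle of degree $d=g+r$, form an irreducible family. If $r\geq 1$, the general $L$ is non-special and defines a map $C\to\PP^r$. We write $K_{p,q}(C,L)$ for the Koszul cohomology of the ring $\bigoplus_{q\geq 0}H^0(C,L^{\otimes q})$ and $b_{p,q}$ for its dimension. Property $N_p$ means that $b_{j,q}=0$ for $j\leq p$ and $q\geq 2$. The largest such $p$ is the \emph{Green--Lazarsfeld index} $\ind(C,L)$.

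\vskip 3pt

Assume $d\leq 2g$, that is, $r\leq g$. Riemann--Roch gives, for $1\leq p\leq r$,
\begin{equation}\label{euler}
b_{p,1}-b_{p-1,2}=p\binom{r+1}{p+1}\,\chi_p,\qquad \mbox{where } \ \chi_p:=1-\frac{(p+1)d}{r(r+1)}.
\end{equation}
Hence $N_p$ can hold only if
\begin{equation}\label{upper}
p\leq \frac{r(r+1)}{d}-2.
\end{equation}
If the resolution is \emph{natural}, that is, if $b_{p,1}\cdot b_{p-1,2}=0$ for all $p$, then (\ref{upper}) is also sufficient. The Prym--Green Conjecture of \cite{CEFS} asks for naturality in degree $2g-2$, and conjectures in the same spirit for other degrees are discussed in \cite{AF} and \cite{FO}. Our main result says that (\ref{upper}) is asymptotically the only obstruction to $N_p$.

\begin{thm}\label{main}
There is an absolute constant $\kappa_0$ with the following property. Let $C$ be a general curve of genus $g$ and $L$ a general line bundle on $C$ of degree $d=g+r$, where $1\leq r\leq g$. If $\kappa:=r^2/d\geq\kappa_0$, then
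$$\kappa-20\sqrt{\kappa\log\kappa}\ \leq\ \ind(C,L)\ <\ \kappa .$$
\end{thm}

No bound on $d/r$ is required. Theorem \ref{effective} is an effective version. With $i:=\ind(C,L)$, the Betti table has the form
\begin{center}
\begin{tabular}{|c|c|c|c|c|c|c|}
\hline
$1$ & $2$ & $\ldots$ & $i$ & $i+1$ & $\ldots$ & $r-1$\\
\hline
$b_{1,1}$ & $b_{2,1}$ & $\ldots$ & $b_{i,1}$ & $b_{i+1,1}$ & $\ldots$ & $b_{r-1,1}$\\
\hline
$0$ & $0$ & $\ldots$ & $0$ & $b_{i+1,2}$ & $\ldots$ & $b_{r-1,2}$\\
\hline
\end{tabular}
\end{center}
and (\ref{euler}) computes $b_{p,1}$ exactly for $p\leq i+1$. The rest of the table is determined to first order.

\begin{cor}\label{betti}
In the situation of Theorem \ref{main}, for all $1\leq p\leq r$ one has
$$b_{p,1}=p\binom{r+1}{p+1}\bigl(\max\{\chi_p,0\}+\varepsilon_p\bigr),\qquad b_{p-1,2}=p\binom{r+1}{p+1}\bigl(\max\{-\chi_p,0\}+\varepsilon_p\bigr),$$
with $0\leq\varepsilon_p\leq 20\sqrt{(\log\kappa)/\kappa}$.
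\end{cor}

Passing to hyperplane sections, we confirm asymptotically what Lorenzini's Minimal Resolution Conjecture \cite{Lo} predicts for property $N_p$. That conjecture is false in its exact form \cite{EPSW}.

\begin{cor}\label{points}
If $d\geq 2r$ and $\kappa=r^2/d\geq\kappa_0$, then $d$ general points in $\PP^{r-1}$ have property $N_p$ for all $p\leq\kappa-20\sqrt{\kappa\log\kappa}$.
\end{cor}

For $p=0$, the sufficiency of (\ref{upper}) follows from the maximal rank theorem of Ballico and Ellia \cite{BE}. For higher syzygies, the sharp results we know of concern degrees close to $2g$ or larger. Voisin \cite{V1}, \cite{V2} proved Green's Conjecture for general canonical curves. Farkas and Kemeny proved the Prym--Green Conjecture in odd genus \cite{FK2} and the Green--Lazarsfeld Secant Conjecture for general pairs \cite{FK1}. Lee, Li and Park \cite{LLP} found the whole Betti table of a general pair when $d\geq 3g-3$. Wang \cite{W} studied the Koszul cohomology of general curves of lower degree by deformation theory.

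To compare, let $d\sim\alpha g$ with $1<\alpha<2$. The Secant Conjecture yields $N_p$ up to $p\sim(\alpha-\frac32)g$, and nothing when $\alpha<\frac32$. By Theorem \ref{main} the true value is
$$\ind(C,L)\sim\frac{(\alpha-1)^2}{\alpha}\,g,$$
which is larger for every such $\alpha$. In degree $3g/2$, for instance, the resolution is linear for about $g/6$ steps.

Two questions are left open. Because of the error term, Theorem \ref{main} does not settle the Prym--Green Conjecture in even genus, which asks for equality in (\ref{upper}). Also, for $p>\kappa$ we show that $b_{p,1}$ is small, but not that it vanishes.

\vskip 4pt

We now describe the proof. With $M_L$ the kernel bundle of $L$, one has to show that $H^1(C,\bigwedge^pM_L\otimes L)=0$. We prove the stronger statement
\begin{equation}\label{twisted}
H^1\Bigl(C,\bigwedge^pM_L\otimes L(-\beta w)\Bigr)=0,
\end{equation}
where $w\in C$ is a general point and $\beta$ is a suitable positive integer. To this end we attach secant lines to a curve of lower genus and let one end of each line tend to $w$. Sections vanish to high order at $w$, so in the limit the lines impose conditions only at their other ends, and the problem splits into a direct sum. Moving these other ends onto an elliptic tail turns each summand into a problem of type (\ref{twisted}) with smaller $g$ and $r$. This is done in Section \ref{step}.

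\vskip 3pt

The summands have different values of $\beta$, and the step applies only while $\beta$ stays large enough. If each step removes degree and dimension in the ratio $d/r$, then $\beta$ runs out for some summands. The point of the argument is that the summands are independent problems, so that \emph{each may be degenerated in its own way}. We use about twice the ratio $d/r$ when $\beta$ is small, and return to $d/r$ as $\beta$ grows. A convexity estimate in Section \ref{index} shows that the total loss is small. The induction stops when the degree reaches twice the genus. In that range, treated in Section \ref{base}, we deduce (\ref{twisted}) from the vanishing theorem for Koszul modules of Aprodu, Farkas, Papadima, Raicu and Weyman \cite{AFPRW}.

\vskip 3pt

Several ingredients have precedents. The splitting is a form of Hirschowitz's \emph{m\'ethode d'Horace}, which was applied to syzygies of points in \cite{HS}. Secant lines are a standard tool in maximal rank problems \cite{BE}. Induction by elliptic tails is the method of \cite{FK2}, and Farkas and Larson \cite{FL} use semistability on elliptic curves to control exterior powers of kernel bundles.

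\section{Secant lines and elliptic tails}\label{step}

Let $C$ be a connected nodal curve and $L$ a globally generated line bundle with $H^1(C,L)=0$. We set $V:=H^0(C,L)$ and $r:=\dim V-1$, and define $M_L$ by the exact sequence
$$0\longrightarrow M_L\longrightarrow V\otimes\OO_C\stackrel{\ev}\longrightarrow L\longrightarrow 0.$$
For $\phi\in V^\vee$ we denote by $\iota_\phi:\bigwedge^pV\to\bigwedge^{p-1}V$ the contraction. A trivialization of $L$ at a point $x$ gives a functional $\ev_x\in V^\vee$, and we abbreviate $\iota_x:=\iota_{\ev_x}$. It also identifies the fibre of $\bigwedge^pM_L\otimes L$ at $x$ with the kernel of $\iota_x$.

\vskip 3pt

For integers $g\geq 0$, $r\geq 1$ and $p$, and a real number $\beta\geq 0$, we write $\VV(g,r,p,\beta)$ for the assertion that
$$H^1\Bigl(C,\bigwedge^pM_L\otimes L\bigl(-\lfloor\beta\rfloor w\bigr)\Bigr)=0$$
for a general pointed curve $(C,w)$ of genus $g$ and a general $L$ of degree $g+r$. It is trivially true for $p<0$, and it stays true when $\beta$ is decreased.

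A nodal pair $(C,L)$ as above, together with any number of smooth marked points, can be smoothed. As $L$ is non-special, its sections extend and the kernel bundles fit into a vector bundle on the family. Smooth marked pairs of given genus and degree form an irreducible family. By semicontinuity, it is therefore enough to check $\VV(g,r,p,\beta)$ on one nodal pair.

\subsection{Attaching secant lines}
Let $C$ be smooth and let $w,x_1,y_1,\ldots,x_h,y_h$ be distinct points, such that $|L|$ separates $x_j$ from $y_j$ for every $j$. We form the nodal curve
$$Y:=C\cup\ell_1\cup\ldots\cup\ell_h,$$
where $\ell_j$ is a copy of the secant line through $x_j$ and $y_j$, attached to $C$ at these two points. Pulling back the hyperplane bundle gives a globally generated line bundle $L_Y$ with $H^0(Y,L_Y)=V$ and $H^1(Y,L_Y)=0$. Thus the genus goes up by $h$, while $r$ is unchanged.

\begin{lem}\label{secants}
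Suppose that $F:=\bigwedge^pM_L\otimes L(-\beta w)$ satisfies $H^1(C,F)=0$, and that the map
$$\Phi:H^0(C,F)\to\Bigl(\bigwedge^{p-1}V\Bigr)^{\oplus h},\qquad G\mapsto\bigl(\iota_{y_j}G(x_j)+\iota_{x_j}G(y_j)\bigr)_j,$$
has rank at least $h\binom{r-1}{p-1}$. Then $F_Y:=\bigwedge^pM_{L_Y}\otimes L_Y(-\beta w)$ satisfies $H^1(Y,F_Y)=0$.
\end{lem}
\begin{proof}
The restriction of $M_{L_Y}$ to $\ell_j$ is $\OO(-1)\oplus\OO^{\oplus(r-1)}$. So the restriction of $F_Y$ is a sum of $\binom{r-1}{p-1}$ copies of $\OO$ and of copies of $\OO(1)$. It has no $H^1$, and the cokernel $Q_j$ of the map $H^0(\ell_j,F_Y)\to F|_{x_j}\oplus F|_{y_j}$ has dimension $\binom{r-1}{p-1}$. By the Mayer--Vietoris sequence, we have to show that $H^0(C,F)\to\bigoplus_jQ_j$ is onto.

A section of $F_Y$ over $\ell_j$ is a linear map $G:\langle\ev_{x_j},\ev_{y_j}\rangle\to\bigwedge^pV$ with $\iota_\phi G(\phi)=0$ for all $\phi$. Polarizing, we get $\iota_{y_j}G(x_j)+\iota_{x_j}G(y_j)=0$. Hence $\Phi$ factors through $\bigoplus_jQ_j$, and the assumption on its rank gives the surjectivity.
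\end{proof}

\subsection{Splitting the kernel bundle}
We fix integers $h\geq e\geq 1$ and a primitive $h$-th root of unity $\zeta$. To distinct smooth points $x_1,\ldots,x_h$ on a curve we associate the vector bundle
$$\cN:=\Bigl\{(f_0,\ldots,f_{e-1})\in\OO^{\oplus e}\ :\ \sum_{l=0}^{e-1}\zeta^{jl}f_l(x_j)=0\ \mbox{ for }j=1,\ldots,h\Bigr\},$$
which has rank $e$ and degree $-h$. This construction works in families of marked curves.

\begin{lem}\label{split}
Let $w,x_1,\ldots,x_h$ be distinct points of a smooth curve $C$, let $L'$ be a non-special globally generated line bundle, and set $L:=L'(ew)$. Let $\beta\geq e$ be an integer such that
\begin{equation}\label{splithyp}
H^1\Bigl(C,\bigwedge^p\bigl(\cN(-w)\oplus M_{L'}\bigr)\otimes L(-\beta w)\Bigr)=0.
\end{equation}
Then the hypotheses of Lemma \ref{secants} hold for suitable points $y_1,\ldots,y_h$.
\end{lem}
\begin{proof}
Put $V':=H^0(C,L')\subseteq V=H^0(C,L)$. Choose a local coordinate $z$ at $w$, and trivialize $L$ near $w$ and at the points $x_j$. By the assumptions on $L'$, there are sections $s_0,\ldots,s_e\in V$ with $s_l=z^l+O(z^{l+1})$. Then $s_e\in V'$ and $V=\langle s_0,\ldots,s_{e-1}\rangle\oplus V'$. In particular $L$ is globally generated. For $\epsilon\in\mathbb C$ we define $\lambda_\epsilon\in\mathrm{End}(V)$ by
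$$\lambda_\epsilon|_{V'}=\mathrm{id},\qquad\lambda_\epsilon(s_l)=\epsilon^{2(e-l)-1}s_l\ \ \mbox{ for }0\leq l\leq e-1.$$
On the surface $C\times\mathbb A^1$, let $\cM$ be the kernel of $\ev\circ\lambda_\epsilon:V\otimes\OO\to L$. It is reflexive, hence locally free. The quotient $(V\otimes\OO)/\cM$ is torsion free, so every restriction $\cM_\epsilon$ is a subsheaf of $V\otimes\OO_C$. For $\epsilon\neq 0$, the map $\lambda_\epsilon$ identifies $\cM_\epsilon$ with $M_L$.

We claim that
$$\cM_0=\OO_C(-w)^{\oplus e}\oplus M_{L'},$$
the first summand corresponding to $s_0,\ldots,s_{e-1}$. This is clear away from $w$, and $\cM_0$ contains $M_{L'}$. Near $w$, for $l\leq e-1$ the bundle $\cM$ has the section
$$s_l\otimes\frac{s_{l+1}}{s_l}-\epsilon^2s_{l+1}\otimes 1,$$
where $\epsilon^2$ is to be replaced by $\epsilon$ if $l=e-1$. So $\cM_0$ contains $s_l\otimes z$, and therefore it contains $\OO_C(-w)^{\oplus e}\oplus M_{L'}$. Both bundles have rank $r$ and degree $-\deg L$, which proves the claim.

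\vskip 3pt

Set $\cF_\epsilon:=\bigwedge^p\cM_\epsilon\otimes L(-\beta w)$. Let $\phi_j\in V^\vee$ be the functional which vanishes on $V'$ and maps $s_l$ to $\zeta^{jl}$ for $l\leq e-1$. The bundle in (\ref{splithyp}) is the subsheaf of $\cF_0$ defined by the conditions $\iota_{\phi_j}G(x_j)=0$, and it has colength $h\binom{r-1}{p-1}$. Thus (\ref{splithyp}) implies that $H^1(C,\cF_0)=0$ and that
$$\Phi_0:H^0(C,\cF_0)\to\Bigl(\bigwedge^{p-1}V\Bigr)^{\oplus h},\qquad G\mapsto\bigl(\iota_{\phi_j}G(x_j)\bigr)_j,$$
has rank $h\binom{r-1}{p-1}$. In particular, for small $\epsilon$ we have $H^1(C,\cF_\epsilon)=0$, and the spaces $H^0(C,\cF_\epsilon)$ form a vector bundle.

Let $y_j$ be the point with coordinate $z=\zeta^j\epsilon^2$. Under the identification given by $\lambda_\epsilon$, the map of Lemma \ref{secants} becomes
$$\Phi_\epsilon:G\mapsto\bigl(\iota_{\ev_{y_j}\circ\lambda_\epsilon}G(x_j)+\iota_{\ev_{x_j}\circ\lambda_\epsilon}G(y_j)\bigr)_j.$$
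The sections in $V'$ vanish to order at least $e$ at $w$. From the definition of $\lambda_\epsilon$ we then get
$$\lim_{\epsilon\to 0}\ \epsilon^{1-2e}\,\ev_{y_j}\circ\lambda_\epsilon=\phi_j.$$
The functional $\ev_{x_j}\circ\lambda_\epsilon$ has a limit which is non-zero on $V'$. It follows that $|L|$ separates $x_j$ from $y_j$ for small $\epsilon\neq 0$. Finally, a holomorphic family of sections $G_\epsilon\in H^0(C,\cF_\epsilon)$ is divisible by $z^\beta$ near $w$, so $G_\epsilon(y_j)=O(\epsilon^{2\beta})$. Since $\beta\geq e$, we conclude that $\epsilon^{1-2e}\Phi_\epsilon$ tends to $\Phi_0$. Hence $\Phi_\epsilon$ has rank at least $h\binom{r-1}{p-1}$ for small $\epsilon\neq 0$.
\end{proof}

The roots of unity in the definition of $\cN$ were chosen for the following reason.

\begin{lem}\label{elliptic}
Let $E$ be an elliptic curve, $\tau\in E$ a point of order $h$, and $x_j:=x+j\tau$ for some $x\in E$. Then for $0\leq i\leq e$ the bundle $\bigwedge^i\cN$ on $E$ is semistable of slope $-ih/e$.
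\end{lem}
\begin{proof}
We lift the translation by $\tau$ to $\OO_E^{\oplus e}$ by the rule $(f_l(z))_l\mapsto(\zeta^lf_l(z+\tau))_l$. This action of $\mathbb Z/h\mathbb Z$ permutes the conditions defining $\cN$. So $\cN$ is the pull-back of a bundle $\overline{\cN}$ on $E/\langle\tau\rangle$, which sits in an exact sequence
$$0\longrightarrow\overline{\cN}\longrightarrow\eta_0\oplus\cdots\oplus\eta_{e-1}\longrightarrow\mathbb C_{\bar x}\longrightarrow 0.$$
The $\eta_l$ are line bundles of degree zero, each mapping onto $\mathbb C_{\bar x}$. They are pairwise non-isomorphic, because $e\leq h$. A subsheaf of $\bigoplus\eta_l$ of non-negative degree is therefore a sum of some of the $\eta_l$. Hence every non-zero subsheaf of $\overline{\cN}$ has degree at most $-1=\deg\overline{\cN}$, and $\overline{\cN}$ is semistable. In characteristic zero, semistability is preserved by finite pull-backs and by exterior powers.
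\end{proof}

\subsection{The induction step}

\begin{prop}\label{induction}
Let $h\geq e\geq 1$ and $\beta\geq e$ be integers, and assume $g\geq h+1$ and $r\geq e+2$. Set
$$\beta_i:=\beta-e+i+\Bigl\lfloor\frac{ih}{e}\Bigr\rfloor+2.$$
If $\VV(g-h-1,\,r-e-1,\,p-i,\,\beta_i)$ holds for all $0\leq i\leq e+1$, then $\VV(g,r,p,\beta)$ holds.
\end{prop}
\begin{proof}
By Lemmas \ref{secants} and \ref{split}, it is enough to prove (\ref{splithyp}) for a general marked curve $(C,w,x_1,\ldots,x_h)$ of genus $g-h$ and a general non-special $L'$ with $r-e+1$ sections. The bundle in (\ref{splithyp}) is the direct sum of the bundles
$$\cG_i:=\bigwedge^i\cN\otimes\bigwedge^{p-i}M_{L'}\otimes L'\bigl((e-\beta-i)w\bigr),\qquad 0\leq i\leq e.$$
The parameter space is irreducible, so we may treat each $i$ separately.

\vskip 3pt

Let $(Z,o)$ be a general pointed curve of genus $g-h-1$, with a general non-special line bundle $B$ having $r-e$ sections. We attach an elliptic curve $E$ to $Z$ at $o$. On $Z\cup E$ we let $L'$ restrict to $B$ on $Z$ and to a bundle $A$ of degree $2$ on $E$. Then $L'$ is non-special and globally generated, it has $r-e+1$ sections, and
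$$M_{L'}|_Z\cong M_B\oplus\OO_Z,\qquad M_{L'}|_E\cong A^\vee\oplus\OO_E^{\oplus(r-e-1)}.$$
We place $w,x_1,\ldots,x_h$ on $E\setminus\{o\}$, with the $x_j$ as in Lemma \ref{elliptic}.

Now smooth these data in a one-parameter family with smooth total space, and twist $\cG_i$ by $\OO(-\beta_iE)$. This does not affect the general fibre. Let $\cG$ be the resulting bundle on $Z\cup E$. Since $\cN$ is trivial on $Z$, the restriction $\cG|_Z$ is a sum of copies of
$$\bigwedge^{p-i}M_B\otimes B(-\beta_io)\quad\mbox{ and }\quad\bigwedge^{p-i-1}M_B\otimes B(-\beta_io).$$
As $\beta_i\leq\beta_{i+1}$, our assumption gives $H^1(Z,\cG|_Z)=0$. On $E$, the bundle $\bigwedge^{p-i}M_{L'}\otimes L'$ is a sum of copies of $A$ and $\OO_E$, while $\OO(-\beta_iE)$ restricts to $\OO_E(\beta_io)$. By Lemma \ref{elliptic}, $\cG|_E(-o)$ is a sum of semistable bundles of slope at least
$$-\frac{ih}{e}+(e-\beta-i)+\beta_i-1>0.$$
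Hence $H^1(E,\cG|_E(-o))=0$. From the exact sequence
$$0\longrightarrow\cG|_E(-o)\longrightarrow\cG\longrightarrow\cG|_Z\longrightarrow 0$$
we obtain $H^1(\cG)=0$, and we conclude by semicontinuity.
\end{proof}

\section{Koszul modules and curves of degree at least $2g$}\label{base}

Let $U$ be a vector space of dimension $k+1\geq 3$. We regard $\bigwedge^2U$ as the space of linear forms on the Grassmannian $\mathbf G$ of planes in $U^\vee$, which has dimension $2k-2$. We write elements of $U\otimes\Sym\,U$ as $1$-forms on $U^\vee$. For a subspace $K\subseteq\bigwedge^2U$, consider the complex
$$K\otimes\Sym^qU\stackrel{\delta}\longrightarrow U\otimes\Sym^{q+1}U\longrightarrow\Sym^{q+2}U,\qquad\delta\bigl((c\wedge c')\otimes v\bigr)=v\,(c\,dc'-c'dc),$$
whose second map is multiplication. By \cite[Theorem 1.3]{AFPRW}, if $K$ has no common zero on $\mathbf G$, then this complex is exact in the middle for all $q\geq k-2$.

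Suppose in addition that $\dim K=2k-1$. For $q=k-2$, the source of $\delta$ and the kernel of the multiplication both have dimension $(k-1)\binom{2k-1}{k-1}$. So $\delta$ is injective in this degree. Its kernel is a torsion free module over $\Sym\,U$, and therefore
\begin{equation}\label{inj}
\delta\ \mbox{ is injective for all }\ q\leq k-2.
\end{equation}

We link (\ref{inj}) to curves through Hermite reciprocity, as is done in \cite{AFPRW} for the tangent developable of a rational normal curve.

\begin{prop}\label{start}
Let $p\geq 0$ and $\beta\geq 1$. If $g\leq r$ and $r\geq 2p+\beta+1$, then $\VV(g,r,p,\beta)$ holds.
\end{prop}
\begin{proof}
We may assume that $\beta$ is an integer. With $k:=r-p$, the hypotheses give
$$p+\beta-1\leq k-2\quad\mbox{ and }\quad g\leq 2k-\beta.$$
Let $U^\vee$ be the space of polynomials $f=c_0z^k+c_1z^{k-1}+\cdots+c_k$. The coefficients $c_i$ and the values $f(x)$, for $x\in\mathbb C$, are elements of $U$.

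\vskip 3pt

The $\beta-1$ forms $c_{i-1}\wedge c_i$, for $1\leq i\leq\beta-1$, cut out a locus of codimension $\beta-1$ in $\mathbf G$. Indeed, represent a point of $\mathbf G$ by a $2\times(k+1)$ matrix. The equations say that among its first $\beta$ columns, any two neighbours are linearly dependent. If exactly $s$ of these columns vanish, the others form at most $s+1$ runs of proportional vectors. So these $\beta$ columns depend on at most $(\beta-s)+(s+1)=\beta+1$ parameters, as required.

At a given point of $\mathbf G$, the form $f(x)\wedge f(y)$ is non-zero for general $x,y$. So for general points $x_j,y_j\in\mathbb C$, the $2k-1$ forms
\begin{equation}\label{forms}
c_{i-1}\wedge c_i\ \ (1\leq i\leq\beta-1),\qquad f(x_j)\wedge f(y_j)\ \ (1\leq j\leq 2k-\beta)
\end{equation}
have no common zero on $\mathbf G$. Since $\dim\mathbf G=2k-2$, they are linearly independent, and (\ref{inj}) applies to their span $K$.

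\vskip 3pt

Let $Y$ be the rational normal curve $\PP^1\subseteq\PP^r$ with secant lines $\ell_1,\ldots,\ell_g$ attached at the first $g$ pairs $x_j,y_j$. Let $w=\infty$, and identify $V$ with the space of polynomials of degree at most $r$. By Serre duality, we must show that
$$H^0\Bigl(Y,\bigwedge^kM_{L_Y}\otimes\omega_Y(\beta w)\Bigr)=0.$$
A basis of $H^0(Y,\omega_Y(\beta w))$ consists of the forms $z^idz$ for $0\leq i\leq\beta-2$, extended by zero to the lines, together with forms $\omega_1,\ldots,\omega_g$. Here $\omega_j$ equals $d\log\frac{z-x_j}{z-y_j}$ on $\PP^1$, is non-zero on $\ell_j$ and vanishes on the other lines. A section of our bundle is a tensor
$$\sum_ju_j\otimes\omega_j+\sum_iu_i'\otimes z^idz,\qquad u_j,u_i'\in\bigwedge^kV,$$
whose value at each point $y\in Y$ is killed by $\iota_y$.

We view elements of $\bigwedge^kV$ as alternating polynomials in $z_1,\ldots,z_k$ and divide them by the Vandermonde determinant. They become symmetric polynomials of degree at most $p+1$ in each variable. Equivalently, they become polynomials of total degree at most $p+1$ in the coefficients $c_1,\ldots,c_k$ of $f=\prod_l(z-z_l)$. The condition along $\ell_j$ says that $u_j$ vanishes for $z_1=x_j$ and for $z_1=y_j$. Hence
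$$u_j=f(x_j)f(y_j)\,v_j,\qquad\mbox{with }\deg v_j\leq p-1.$$
The condition along $\PP^1$ says that
\begin{equation}\label{along}
\sum_ju_j\,\omega_j(z_l)+\sum_iu_i'\,z_l^idz_l=0\qquad\mbox{for }l=1,\ldots,k.
\end{equation}
We add these $k$ equations. One has $\sum_l\omega_j(z_l)=d\log\bigl(f(x_j)/f(y_j)\bigr)$. By Newton's formulas, $\sum_lz_l^idz_l$ is a combination of $dc_1,\ldots,dc_{i+1}$. Therefore the form
$$\Theta:=\sum_{j=1}^gv_j\bigl(f(y_j)\,df(x_j)-f(x_j)\,df(y_j)\bigr)$$
involves only $dc_1,\ldots,dc_{\beta-1}$.

Now use $c_0$ to make the $v_j$ homogeneous of degree $p-1$, and regard $\Theta$ as a form on $U^\vee$. Then $\Theta=\sum_{i=0}^{\beta-1}\theta_idc_i$, where $\deg\theta_i=p$ and $\sum_ic_i\theta_i=0$. Summation by parts gives
$$\Theta=\sum_{i=1}^{\beta-1}\Bigl(\sum_{l\geq i}c_l\theta_l\Bigr)\,\frac{c_{i-1}dc_i-c_idc_{i-1}}{c_{i-1}c_i}.$$
After multiplication by $c_0\cdots c_{\beta-1}$, the equality of these two expressions for $\Theta$ yields an element of the kernel of $\delta$ of degree $q=p+\beta-1\leq k-2$. In the basis (\ref{forms}), its coefficient at $f(x_j)\wedge f(y_j)$, for $j\leq g$, is $\pm c_0\cdots c_{\beta-1}v_j$. By (\ref{inj}) all $v_j$ vanish, hence so do all $u_j$. Then (\ref{along}) says that the polynomial $\sum_iu_i'z^i$, of degree less than $k$, has the $k$ roots $z_1,\ldots,z_k$. So all $u_i'$ vanish as well.
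\end{proof}

\section{The Green--Lazarsfeld index of a general curve}\label{index}

It remains to choose the number $h$ of secant lines at each step of the induction. We fix an integer $n\geq 4$ and real numbers $m\geq 2$ and $R\geq 1$, and we set
$$\nu:=n-3,\qquad\Lambda:=2mn.$$
We define a function $u$ on the real line by
$$u(\beta):=\beta+\Lambda\Bigl(2+\log\frac R\beta\Bigr)\ \mbox{ for }\beta\geq\Lambda,\qquad u(\beta):=u(\Lambda)\ \mbox{ for }\beta\leq\Lambda.$$
It is convex, with derivative $u'(\beta)=1-\Lambda/\max\{\beta,\Lambda\}$.

To a quadruple $(g,r,p,\beta)$ with $g,p\geq 0$ and $1\leq r\leq R$ we attach the numbers
$$d:=g+r,\qquad\rho:=\frac{\nu r}{n},\qquad P:=p+2n,\qquad\mu:=\frac{\rho-\beta}{P}.$$
We call the quadruple \emph{admissible} if $\beta\geq\Lambda$, $\ 2\leq\mu\leq m$, and
\begin{equation}\label{adm}
d+4m\Lambda\log\frac P{2n}\ \leq\ \mu\bigl(2\rho-u(\beta)-\mu P\bigr).
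\end{equation}
The right hand side equals $\mu(\rho+\beta-u(\beta))$. Up to correction terms, (\ref{adm}) thus reads $d\leq r(r-\beta)/p$. This is essentially the condition that the bundle in (\ref{twisted}) have non-negative Euler characteristic.

\begin{prop}\label{admissible}
The assertion $\VV(g,r,p,\beta)$ holds for every admissible quadruple.
\end{prop}
\begin{proof}
We use induction on $r$. Note that $r\geq\rho=\beta+\mu P\geq\beta+2p+4n$. If $g\leq r$, then Proposition \ref{start} applies. So assume $g>r$, and set
$$\beta_*:=\max\{\beta-\nu,\Lambda\},\qquad t:=\frac\Lambda{\beta_*}\in(0,1],\qquad a:=\mu(1+t).$$
Then $a\geq 2$ and $an\leq\Lambda$. We apply Proposition \ref{induction} to $\lfloor\beta\rfloor$, with
$$e:=n-1,\qquad h:=\lfloor(a-1)e\rfloor.$$
This is allowed, because $e\leq h<an\leq\Lambda\leq\beta<r<g$ and $r\geq 4n$. The numbers $\beta_i$ of that proposition are at most $\beta-\nu+ai$. It is therefore enough to prove $\VV(g',r',p',\beta')$ for
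$$g':=g-h-1,\quad r':=r-n,\quad p':=p-i,\quad\beta':=\beta_*+ai,$$
where $0\leq i\leq\min\{n,p\}$. We mark the numbers attached to this quadruple with a prime. Then
$$\rho'=\rho-\nu,\qquad P'=P-i,\qquad d'\leq d-a\nu,\qquad\Lambda\leq\beta'\leq\beta_*+\Lambda.$$

\vskip 3pt

We first compare $\mu'$ with $\mu$. From the definitions,
\begin{equation}\label{mu}
(\mu-\mu')P'=(\beta_*-\beta+\nu)+\mu ti,\qquad\mbox{where }\ 0\leq\beta_*-\beta+\nu\leq\nu.
\end{equation}
So $\mu'\leq\mu\leq m$, and
\begin{equation}\label{room}
\rho'-\beta'=\mu'P'\geq\mu(P'-i)-\nu\geq 2(p'+n)-\nu>2p'+1.
\end{equation}
In particular $\mu'>0$ and $\beta'<R$, whence $u(\beta')\geq\beta'+2\Lambda$.

\vskip 3pt

Next we show that the new quadruple satisfies (\ref{adm}). By convexity,
$$u(\beta_*)=u(\beta-\nu)\leq u(\beta)-(1-t)\nu$$
and
$$u(\beta')-u(\beta_*)\leq ai\cdot u'(\beta_*+\Lambda)=\frac{ai}{1+t}=\mu i.$$
Together these give
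$$2\rho'-u(\beta')-\mu P'\ \geq\ 2\rho-u(\beta)-\mu P-(1+t)\nu.$$
The right hand side does not depend on $i$, and this is what dictates the choice of $a$. Put $\Psi(s):=s\bigl(2\rho'-u(\beta')-sP'\bigr)$. Multiplying by $\mu$ and using (\ref{adm}), we obtain
\begin{equation}\label{psi}
\Psi(\mu)\ \geq\ d'+4m\Lambda\log\frac P{2n}.
\end{equation}
To pass from $\mu$ to $\mu'$, we use $(\mu+\mu')P'\geq 2(\rho'-\beta')$ and find
$$\Psi(\mu')-\Psi(\mu)=(\mu-\mu')\bigl((\mu+\mu')P'-2\rho'+u(\beta')\bigr)\geq(\mu-\mu')(2\Lambda-\beta').$$
If $\beta_*=\Lambda$, then $\beta'\leq 2\Lambda$ and this is non-negative. Otherwise $\beta_*=\beta-\nu$. Since $t\beta'\leq 2\Lambda$ and $i\leq P'$, equation (\ref{mu}) then gives
$$(\mu-\mu')\beta'=\frac{\mu ti\beta'}{P'}\leq\frac{2m\Lambda i}{P'}\leq 4m\Lambda\log\frac P{P'}.$$
In both cases (\ref{psi}) implies $\Psi(\mu')\geq d'+4m\Lambda\log\frac{P'}{2n}$, which is (\ref{adm}) for the new quadruple.

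\vskip 3pt

If $\mu'\geq 2$, the new quadruple is admissible and the induction hypothesis applies. If $\mu'<2$, then
$$d'\leq\Psi(\mu')=\mu'\bigl(\rho'+\beta'-u(\beta')\bigr)\leq 2r',$$
that is, $g'\leq r'$. By (\ref{room}) we have $r'\geq 2p'+\beta'+1$, so Proposition \ref{start} applies.
\end{proof}

We can now prove the effective form of our main result.

\begin{thm}\label{effective}
Let $[C,L]$ be a general pair of genus $g$ and degree $d=g+r$, where $1\leq r\leq g$. If $p\geq 2$ is an integer with
$$p\ \leq\ \frac{r^2}{d}\Bigl(1-18\sqrt{\frac{\log p}{p}}\,\Bigr),$$
then $L$ has property $N_{p-1}$.
\end{thm}
\begin{proof}
Put $\theta:=\sqrt{(\log p)/p}$. The hypothesis forces $\theta<1/18$, hence $\log p>7$. We take
$$n:=\lceil 1/\theta\rceil,\qquad m:=r/p,\qquad R:=r.$$
Then $19\leq n\leq\frac{19}{18\theta}$, and $m>2$ because $2r\leq d<r^2/p$. We check that $(g,r,p,\Lambda)$ is admissible. Using $\Lambda=2nr/p$, we find
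\begin{gather*}
m\geq\mu\geq m\Bigl(1-\frac3n-\frac{4n}p\Bigr)>0,\qquad\rho+\Lambda-u(\Lambda)\geq r\Bigl(1-\frac3n-\frac{2n\log p}p\Bigr)>0,\\
4m\Lambda\log\frac P{2n}\leq mr\,\frac{8n\log p}p.
\end{gather*}
Thus (\ref{adm}) holds as soon as
$$d\leq\frac{r^2}p\Bigl(1-\frac6n-\frac{n(4+10\log p)}p\Bigr).$$
This follows from the hypothesis, since the two subtracted terms add up to at most $6\theta+\frac{19}{18}\bigl(10+\frac47\bigr)\theta<18\theta$. Moreover (\ref{adm}) gives $2r\leq d\leq\mu r$, so $\mu\geq 2$. By Proposition \ref{admissible}, $\VV(g,r,p,\Lambda)$ holds, and hence so does $\VV(g,r,p,0)$. As $L$ is non-special, this means that
$$K_{p-1,2}(C,L)\cong H^1\Bigl(C,\bigwedge^pM_L\otimes L\Bigr)=0.$$

By duality \cite[Theorem 2.c.6]{G}, the group $K_{j,q}(C,L)$ is dual to the group $K_{r-1-j,\,2-q}$ of the module $\bigoplus_sH^0(C,K_C\otimes L^{\otimes s})$. This module is zero in negative degrees. So $K_{j,q}(C,L)=0$ for $q\geq 3$. Furthermore, in the lowest strand of a minimal resolution a zero term is followed only by zeros. Hence $K_{j,2}(C,L)=0$ for all $j\leq p-1$.
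\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The upper bound follows from (\ref{upper}), as $r\leq d$. For the lower bound, set $p_1:=\lfloor\kappa-19\sqrt{\kappa\log\kappa}\rfloor$. Since $p_1/\kappa\to 1$, the integer $p_1$ satisfies the hypothesis of Theorem \ref{effective} once $\kappa$ exceeds an absolute constant. Thus $\ind(C,L)\geq p_1-1\geq\kappa-20\sqrt{\kappa\log\kappa}$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{betti}]
By (\ref{euler}), the two formulas define the same number $\varepsilon_p\geq 0$, and $\varepsilon_p=0$ for $p\leq p_1$. For larger $p$ we use the Boij--S\"oderberg decomposition, as in \cite{LLP}. The coordinate ring of $C$ is Cohen--Macaulay of codimension $r-1$ and regularity $2$. By \cite{ES}, its Betti table is a non-negative combination of the pure tables with degree sequences $\{0,\ldots,r+1\}\setminus\{1,j\}$, for $2\leq j\leq r+1$. The Herzog--K\"uhl formula for pure tables then gives
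$$\frac{b_{p,1}}{p\binom{r+1}{p+1}}=\sum_j\gamma_j\max\Bigl\{1-\frac{p+1}j,\,0\Bigr\},\qquad\mbox{with }\gamma_j\geq 0.$$
This is non-increasing in $p$ and equals $\chi_{p_1}$ for $p=p_1$. Hence for $p\geq p_1$
$$\varepsilon_p\leq\chi_{p_1}\leq 19\sqrt{\frac{\log\kappa}\kappa}+\frac1r\leq 20\sqrt{\frac{\log\kappa}\kappa},$$
where we used $r\geq 2\kappa$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{points}]
Take a general pair $[C,L]$ of degree $d$ and genus $g=d-r\geq r$. By Theorem \ref{main}, the curve $C\subseteq\PP^r$ is projectively normal. So a general hyperplane section is a set of $d$ points in $\PP^{r-1}$ with the same Betti numbers as $C$. These points span $\PP^{r-1}$, and they impose independent conditions on quadrics because $L$ is non-special. Configurations with these two properties form an open set on which the Hilbert function is constant. On this set the Betti numbers are upper semicontinuous, and the claim follows.
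\end{proof}

\end{document}
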